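\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}

\begin{document}

\title{On the exact overlaps conjecture over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the dimension of every self-similar measure on a non-archimedean local field, without any separation assumption. Over $\Q_p$ it equals $\min\{1,h/\chi\}$, where $h$ is the entropy rate of the random walk and $\chi$ is its Lyapunov exponent. Hence the exact overlaps conjecture is true over $\Q_p$, both for measures and for sets. The same holds over the other non-archimedean local fields, including those of positive characteristic, unless the contraction ratios lie in a proper closed subfield. In general the dimension is a minimum over subspaces, and this formula extends to homotheties in any dimension.

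We give two applications. The sum $C+\theta C'$ of two missing-digit Cantor sets in $\Q_p$ or $\F_p((z))$ has the expected dimension for every irrational $\theta$. Furthermore, every binary time-invariant convolutional code satisfying an irrationality condition attains the capacity of the binary symmetric channel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dimension of self-similar sets and measures with overlaps has long been a central problem of fractal geometry. Let $K$ be $\R$ or a non-archimedean local field, with the absolute value normalized so that $\dim_H K=1$. Consider a finite family of contractions
\begin{equation}\label{eq:ifs}
\ph_i(x)=r_ix+a_i,\qquad 0<|r_i|<1,\quad i\in\Lambda,
\end{equation}
and a probability vector $(q_i)_{i\in\Lambda}$ with positive entries. There is a unique non-empty compact set $E=\bigcup_i\ph_i(E)$, and a unique probability measure $\mu=\sum_iq_i\,\ph_i\mu$. We call these the \emph{self-similar set} and the \emph{self-similar measure}. Let $\om_1,\om_2,\dots$ be independent letters with law $(q_i)$, and put
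\[
h:=\lim_{n\to\infty}\frac1nH(\ph_{\om_1}\circ\dots\circ\ph_{\om_n}),\qquad \chi:=-\sum_{i\in\Lambda}q_i\log|r_i|,
\]
where $H$ is Shannon entropy. The \emph{similarity dimension} is the number $s$ with $\sum_i|r_i|^s=1$. The family has an \emph{exact overlap} if two different words give the same composition. One always has
\begin{equation}\label{eq:upper}
\dim\mu\le\min\{1,h/\chi\}\qquad\text{and}\qquad\dim_HE\le\min\{1,s\}.
\end{equation}
The \emph{exact overlaps conjecture}, which goes back to Simon \cite{Simon}, asserts for $K=\R$ that the second inequality can be strict only if there is an exact overlap. In its stronger form it asserts that the first inequality is always an equality.

Over $\R$ the conjecture is now a theorem. Hochman \cite{Hochman14} proved it under an exponential separation condition, which covers algebraic parameters, and Shmerkin \cite{Shmerkin} obtained a version of this result for $L^q$ dimensions. Varj\'u \cite{Varju} treated Bernoulli convolutions with transcendental parameter, and Rapaport \cite{Rapaport22} treated algebraic ratios with arbitrary translations. Exponential separation can fail even when there is no exact overlap (cf.~\cite{Baker,BK}). The general case was settled recently by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}. For diagonal self-affine sets we refer to \cite{Rapaport26}.

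Much less is known over the non-archimedean local fields, that is, the finite extensions of $\Q_p$ and $\F_p((z))$. Abram and Lagarias \cite{AL} and Hare and V\'avra \cite{HV} studied $p$-adic sets and measures whose structure is described by finite automata. As far as we know, equality in \eqref{eq:upper} has not been proved over any such field for general overlapping systems, even under exponential separation. In positive characteristic there is an additional obstacle. Haar measure on $\F_p[[z^2]]$ has dimension $1/2$ and equals its own convolution square, so the smoothing by repeated convolution which underlies \cite{Hochman14} does not occur.

In this paper we solve the problem over all of these fields. The answer is simplest over $\Q_p$.

\begin{theorem}\label{thm:Qp}
Let $K=\Q_p$. Every self-similar measure $\mu$ on $K$ is exact dimensional, and
\[
\dim\mu=\min\{1,h/\chi\}.
\]
If there is no exact overlap, then $\dim_HE=\min\{1,s\}$.
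\end{theorem}

Other fields have proper closed subfields, and these can also make the dimension drop. Our next result describes their effect exactly. We allow the translations $a_i$ in \eqref{eq:ifs} to lie in $K^d$, with the maximum norm. Let $F$ be the smallest closed subfield of $K$ which contains all the $r_i$. If $V\subseteq K^d$ is an $F$-subspace, then the $\ph_i$ induce maps of $K^d/V$, and we denote the entropy rate of the induced maps by $h(V)$.

\begin{theorem}\label{thm:local}
Let $K$ be a non-archimedean local field of any characteristic, and let $\mu$ be the self-similar measure on $K^d$ defined by \eqref{eq:ifs}. Then $\mu$ is exact dimensional, and
\[
\dim\mu=\min_V\left\{\dim_HV+\frac{h(V)}{\chi}\right\},
\]
where $V$ runs over the $F$-subspaces of $K^d$, and $\dim_HV=\dim_FV/[K:F]$.
\end{theorem}

\begin{corollary}\label{cor:generate}
Theorem \ref{thm:Qp} holds over every non-archimedean local field $K$, provided that no proper closed subfield of $K$ contains all the ratios $r_i$.
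\end{corollary}

Example \ref{ex:subfield} shows that this proviso cannot be omitted. Both theorems are special cases of Theorem \ref{thm:general}, which concerns commuting similarities of totally disconnected abelian groups.

In Section \ref{sec:applications} we give two applications. The first is a counterpart of Furstenberg's problem on irrational projections of self-similar sets, which was solved over $\R$ in \cite{Hochman14}.

\begin{theorem}\label{thm:sums}
Let $(K,K_0,\varpi)$ be $(\Q_p,\Q,p)$ or $(\F_p((z)),\F_p(z),z)$. For a non-empty set $D\subseteq\{0,\dots,p-1\}$, put $C_D:=\{\sum_{j\ge0}d_j\varpi^j:d_j\in D\}$. Then for any two such sets $D,D'$ and every $\theta\in K\setminus K_0$,
\[
\dim_H(C_D+\theta C_{D'})=\min\{1,\dim_HC_D+\dim_HC_{D'}\}.
\]
\end{theorem}

The second application uses characteristic $2$. Let $\Theta$ be a $d\times n$ matrix over $\F_2[[z]]$ of rank $d$, where $1\le d<n$. Its kernel in $\F_2[[z]]^n$ is a time-invariant convolutional code of rate $1-d/n$, in general with infinite memory. Elias \cite{Elias} showed that randomly chosen convolutional codes attain the capacity of the binary symmetric channel. We show that randomness can be replaced by irrationality.

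\begin{theorem}\label{thm:codes}
Suppose the $d\times d$ minors of $\Theta$ are linearly independent over $\F_2(z)$. Let $e\in\F_2[[z]]^n$ have independent coefficients, each equal to $1$ with probability $\ep\in(0,1)$. If
\[
1-\frac dn\le1+\ep\log_2\ep+(1-\ep)\log_2(1-\ep),
\]
then there is a Borel map which, for every $c\in\ker\Theta$, recovers $c$ from $c+e$ almost surely.
\end{theorem}

For instance, this applies to the code $\{(\theta f,f):f\in\F_2[[z]]\}$ of rate $1/2$ whenever the coefficients of $\theta\in\F_2[[z]]$ are not eventually periodic. We obtain no bound on the decoding delay or on the complexity of the decoder.

After the preliminaries in Section \ref{sec:prelim}, the proof has three parts. If $\dim\mu<h/\chi$, then a linear amount of the entropy of the $n$th step of the walk lies at very small scales, whose location we cannot control. In Section \ref{sec:hidden} we show that this forces a linear amount of branching at those scales. In Section \ref{sec:invariant} we deduce that $\mu$ is almost invariant, at small scales, under a non-trivial closed subgroup. In Section \ref{sec:formula} we pass to the quotient and argue by induction.

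Several of the ideas come from work over $\R$. The strategy of detecting entropy at uncontrolled scales through two-point splittings and sums of independent copies, in place of an inverse theorem, is due to the recent proofs \cite{OpenAI,KK}. Saturation along a subspace was introduced by Hochman \cite{Hochman15}. Lemma \ref{lem:exact} follows the argument of Feng and Hu \cite{FH}, and conditioning on the letter counts of blocks is a device from \cite{GSSY}. We use no theorem from these papers, and prove everything we need beyond standard facts of probability and information theory. Some questions that remain are collected in Section \ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

We write $H(\cdot\mid\cdot)$ for conditional entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, with natural logarithms. We use their chain rules freely. We also need Pinsker's inequality, which says that the relative entropy of two probability vectors is at least half the square of their $\ell^1$ distance (cf.~\cite{CT}).

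\subsection{Filtered groups}

By a \emph{filtered group} we mean an abelian topological group $G$ with a decreasing sequence $(G_u)_{u\in\Z}$ of compact open subgroups, whose union is $G$ and whose intersection is $\{0\}$. For $x\ne0$ let $v(x)$ be the largest $u$ with $x\in G_u$. We fix $b>1$ and give $G$ the metric $b^{-v(x-y)}$. Its balls are the cosets
\[
[x]_u:=x+G_u.
\]
A \emph{similarity of order} $k$ is an automorphism $A$ of $G$ such that $AG_u=G_{u+k}$ for all $u$.

From now on we fix commuting similarities $A_i$ of orders $v_i\ge1$, indexed by a finite set $\Lambda$ with $1\in\Lambda$. Put $v_*:=\max_iv_i$. The indices $[G_u:G_{u+1}]$ are finite and have period $v_1$ in $u$, so they are bounded by some $Q\ge2$. Moreover,
\begin{equation}\label{eq:index}
\log_b[G_u:G_{u+m}]=m\dim G+O(1),\qquad\text{where}\quad\dim G:=\frac{\log_b[G_0:G_{v_1}]}{v_1},
\end{equation}
uniformly in $u\in\Z$ and $m\ge0$. Considering the Haar measure of balls, we see that $\dim G$ is the Hausdorff dimension of $G$.

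A subgroup $V$ is called \emph{invariant} if it is closed and $A_iV=V$ for all $i$. Then $V$ and $G/V$ are filtered by $V\cap G_u$ and $(G_u+V)/V$ respectively. Each $A_i$ induces on both a similarity of order $v_i$, and $\dim G=\dim V+\dim G/V$.

\subsection{Self-similar measures on filtered groups}

Let $\ph_i(x):=A_ix+a_i$ with $a_i\in G$. For a word $\bi=i_1\dots i_n$ we write
\[
\ph_\bi(x):=\ph_{i_1}\circ\dots\circ\ph_{i_n}(x)=A_\bi x+a_\bi,\qquad v(\bi):=v_{i_1}+\dots+v_{i_n},\qquad q_\bi:=q_{i_1}\cdots q_{i_n}.
\]
Let $\om=(\om_j)_{j\ge1}$ be as in the introduction, let $\sigma$ be the left shift, and put
\[
W_n:=\om_1\dots\om_n,\qquad X:=\lim_{n\to\infty}a_{W_n}.
\]
The self-similar measure $\mu$ is the law of $X$. We have
\begin{equation}\label{eq:split}
X=a_{W_n}+A_{W_n}(X\circ\sigma^n),
\end{equation}
where $X\circ\sigma^n$ has law $\mu$ and is independent of $W_n$. Set $\chi:=\log b\cdot\sum_iq_iv_i$ and $h:=\lim_nH(\ph_{W_n})/n$. By subadditivity, $H(\ph_{W_n})\ge nh$ for all $n$. For an invariant subgroup $V$, let $h(V)$ be the entropy rate of the maps induced on $G/V$. Our general result is the following.

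\begin{theorem}\label{thm:general}
The measure $\mu$ is exact dimensional, and
\[
\dim\mu=\min\left\{\dim V+\frac{h(V)}{\chi}:V\text{ is an invariant subgroup of }G\right\}.
\]
\end{theorem}

Changing $b$ multiplies both sides by the same constant, so in the proof we take $\log b=1$. After shifting the indices of the filtration we may assume that all $a_i$ lie in $G_0$. Then $X\in G_0$, and $X-a_{W_n}\in G_{v(W_n)}$. Put $u_n:=\lfloor\chi n\rfloor$. The law of large numbers gives
\begin{equation}\label{eq:lln}
\E|v(W_n)-u_n|=o(n).
\end{equation}
For $L\ge1$, let $\Lambda_L$ be the set of words $\bi$ with $v(\bi)\ge L$ which have no proper prefix with this property. Then
\begin{equation}\label{eq:stop}
\mu=\sum_{\bi\in\Lambda_L}q_\bi\,\ph_\bi\mu,\qquad\text{and}\qquad L\le v(\bi)<L+v_*\quad\forall\,\bi\in\Lambda_L.
\end{equation}

\subsection{Dimension and mutual information}

Define $\iota:=I(\om_1;X)=H(\om_1)-H(\om_1\mid X)$.

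\begin{lemma}\label{lem:exact}
The measure $\mu$ is exact dimensional, and
\[
\dim\mu=\frac{\iota}{\chi}=\lim_{u\to\infty}\frac{H([X]_u)}{u}.
\]
\end{lemma}

\begin{proof}
Let $f_u$ be the value of $-\log\PP(\om_1=i\mid[X]_u)$ at $i=\om_1$. By martingale convergence, $f_u$ tends almost surely to a function $f$ with $\E f=H(\om_1\mid X)$. By Chung's maximal inequality \cite{Chung}, $\sup_uf_u$ is integrable. Bayes' formula gives
\[
-\log\mu([X]_u)=-\log q_{\om_1}-f_u-\log\mu\big([X\circ\sigma]_{u-v_{\om_1}}\big).
\]
We iterate this $n$ times, starting from $u=v(W_n)$. Since $\mu(G_0)=1$, we obtain
\[
-\log\mu\big([X]_{v(W_n)}\big)=\sum_{j=0}^{n-1}\Big(-\log q_{\om_{j+1}}-f_{v(W_n)-v(W_j)}(\sigma^j\om)\Big).
\]
Put $g_k:=\sup_{u\ge k}|f_u-f|$. As $v(W_n)-v(W_j)\ge n-j$, replacing each $f_u$ by $f$ changes the sum by at most $\sum_{j<n}g_{n-j}(\sigma^j\om)$. The $g_k$ tend to zero almost surely and have an integrable majorant, so this error is almost surely $o(n)$ by Maker's ergodic theorem \cite{Maker}. By Birkhoff's theorem the sum is therefore $n\iota+o(n)$. Since $v(W_n)/n\to\chi$ and $v(W_n)$ has bounded increments, it follows that
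\[
-\frac1u\log\mu([X]_u)\to\frac\iota\chi\qquad\text{almost surely}.
\]
Finally, $[X]_u$ takes at most $Q^u$ values, so $\PP(-\log\mu([X]_u)>u\log Q+t)\le \exp(-t)$ for $t\ge0$. Hence the convergence also holds in $L^1$.
\end{proof}

\begin{lemma}\label{lem:info}
We have $I(W_n;X)=n\iota$ for all $n$, and $\iota\le h$. Furthermore,
\[
I(W_n;X\mid[X]_{u_n})=o(n).
\]
\end{lemma}

\begin{proof}
Given $W_j$, the points $X$ and $X\circ\sigma^j$ determine each other. Thus
\[
H(W_n\mid X)=\sum_{j=0}^{n-1}H(\om_{j+1}\mid W_j,X\circ\sigma^j)=nH(\om_1\mid X),
\]
which is the first statement. By \eqref{eq:split}, $I(W_n;X)=I(\ph_{W_n};X)\le H(\ph_{W_n})$, so $\iota\le h$. Next, \eqref{eq:lln} gives
\[
H([X]_{u_n}\mid W_n)\le\log Q\cdot\E(u_n-v(W_n))^+=o(n).
\]
By Lemma \ref{lem:exact} this yields $I(W_n;[X]_{u_n})=n\iota+o(n)$. Subtracting from $I(W_n;X)=n\iota$ gives the last statement.
\end{proof}

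\section{Entropy hidden at small scales}\label{sec:hidden}

For a finitely supported probability measure $\nu$ on $G$, define its \emph{branching} at scale $u$ by
\[
\beta_u(\nu):=1-\sum_{c\in G/G_u}\max\{\nu(c'):c'\in G/G_{u+1},\ c'\subseteq c\}.
\]
If $Y$ has law $\nu$, this is the probability that the best guess of $[Y]_{u+1}$ from $[Y]_u$ is wrong. The entropy of $\nu$ can be much larger than $\sum_u\beta_u(\nu)$, as happens for the uniform measure on $\{p,p^2,\dots,p^N\}\subset\Q_p$. The next lemma shows that this is impossible when sums of independent copies of $Y$ have little entropy.

\begin{lemma}\label{lem:copies}
Let $Y,Y_1,\dots,Y_M$ be independent with a finitely supported law $\nu$, and put $S:=Y_1+\dots+Y_M$. Then for every $u_0\in\Z$,
\[
H(Y\mid[Y]_{u_0})\le\frac{H(S)}{M}+(2+M\log Q)\sum_{u\ge u_0}\beta_u(\nu).
\]
\end{lemma}

\begin{proof}
Write $\mathbf Y_u:=([Y_1]_u,\dots,[Y_M]_u)$. For large $u$ this determines $Y_1,\dots,Y_M$. So by the chain rule,
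\begin{equation}\label{eq:chain}
M\,H(Y\mid[Y]_{u_0})\le H(S)+\sum_{u\ge u_0}H(\mathbf Y_{u+1}\mid\mathbf Y_u,S).
\end{equation}

Fix $u$ and condition on a value of $\mathbf Y_u$. The $Y_j$ remain independent. Let $c_j$ be a most likely value of $[Y_j]_{u+1}$, and put
\[
\xi_j:=[Y_j]_{u+1}-c_j\in G_u/G_{u+1},\qquad \rho:=\sum_{j=1}^M\PP(\xi_j\ne0).
\]
The sum $S$ determines $\Sigma:=\xi_1+\dots+\xi_M$. Let $J$ be the indicator of the event that at least two of the $\xi_j$ are non-zero. By independence, $\PP(J=1)\le\rho^2$. The indicator of an event of probability $t$ has entropy at most $2\sqrt t$, so $H(J)\le2\rho$.

The event $\{\Sigma=0,\ J=0\}$ occurs exactly when all the $\xi_j$ vanish. Its complement has probability at most $\rho$, and $(\xi_1,\dots,\xi_M)$ takes at most $Q^M$ values. Hence
\[
H(\xi_1,\dots,\xi_M\mid S)\le H(J)+H(\xi_1,\dots,\xi_M\mid\Sigma,J)\le(2+M\log Q)\rho.
\]
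The average of $\rho$ over the values of $\mathbf Y_u$ is $M\beta_u(\nu)$. We substitute in \eqref{eq:chain} and divide by $M$.
\end{proof}

Let $k\in\N$, and let $n$ be a multiple of $k$. Cut $W_n$ into $n/k$ blocks of length $k$, and let $T_n$ record how often each letter occurs in each block. Since the $A_i$ commute, $T_n$ determines $A_{W_{jk}}$ for $0\le j\le n/k$. It also determines $v(W_n)$. Let $\nu_{T_n}$ denote the conditional law of $a_{W_n}$ given $T_n$.

\begin{proposition}\label{prop:branching}
Suppose $\iota<h$. Then there are $k\in\N$ and $c>0$ such that, for all large multiples $n$ of $k$,
\[
\sum_{u\ge u_n}\E\,\beta_u(\nu_{T_n})\ge cn.
\]
\end{proposition}

\begin{proof}
Put $\gamma:=h-\iota$, and write $Y:=a_{W_n}$ and $T:=T_n$. Choose first $k$ and then $M$ so large that
\begin{equation}\label{eq:kM}
\frac{|\Lambda|\log(k+1)}{k}\le\frac\gamma2\qquad\text{and}\qquad\frac{|\Lambda|^k\log(M+1)}{kM}\le\frac\gamma4.
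\end{equation}

\medskip
{\em Step 1.} We bound the hidden entropy from below. By \eqref{eq:kM} we have $H(T)\le\gamma n/2$. The pair $(T,Y)$ determines $\ph_{W_n}$, so $H(T,Y)\ge nh$. Since $X-Y\in G_{v(W_n)}$, it follows from \eqref{eq:lln} that $H([Y]_{u_n}\mid[X]_{u_n},T)=o(n)$. Thus Lemma \ref{lem:exact} gives
\[
H(T,[Y]_{u_n})\le H(T)+H([X]_{u_n})+o(n)\le\frac{\gamma n}{2}+n\iota+o(n).
\]
Subtracting, we get
\begin{equation}\label{eq:hidden}
H(Y\mid T,[Y]_{u_n})\ge\frac{\gamma n}2-o(n).
\end{equation}

\medskip
{\em Step 2.} We bound the entropy of a sum of copies. Fix a value of $T$. Every point in the support of $\nu_T$ has the form
\[
\sum_{j=0}^{n/k-1}B_ja_{\bi_j},\qquad\bi_j\in\Lambda^k,
\]
where the maps $B_j=A_{W_{jk}}$ depend only on $T$. A sum $S$ of $M$ such points is determined once we know, for each $j$ and each $\bi\in\Lambda^k$, how many of the summands have $\bi_j=\bi$. So $S$ takes at most $(M+1)^{|\Lambda|^kn/k}$ values, and \eqref{eq:kM} gives $H(S)/M\le\gamma n/4$.

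Now apply Lemma \ref{lem:copies} to $\nu_T$, starting at the scale $u_n$, and average over $T$. By \eqref{eq:hidden},
\[
(2+M\log Q)\sum_{u\ge u_n}\E\,\beta_u(\nu_T)\ge\frac{\gamma n}{4}-o(n).
\]
As $M$ does not depend on $n$, the proposition follows.
\end{proof}

\section{Almost invariant translations}\label{sec:invariant}

For a finite signed measure $\nu$ on $G$ and $x\in G$, put
\[
\|\nu\|_u:=\sum_{c\in G/G_u}|\nu(c)|,\qquad D_u(x):=\|\mu*\delta_x-\mu\|_u.
\]
The quantity $D_u(x)$ is non-decreasing in $u$ and depends only on $[x]_u$. It satisfies $D_u(-x)=D_u(x)$ and $D_u(x+y)\le D_u(x)+D_u(y)$. For any word $\bi$ we have
\begin{equation}\label{eq:scale}
\|(\ph_\bi\mu)*\delta_x-\ph_\bi\mu\|_u=D_{u-v(\bi)}(A_\bi^{-1}x).
\end{equation}

We first show that the branching found above produces small translations which hardly move $\mu$.

\begin{proposition}\label{prop:translation}
Suppose $\iota<h$. Then for all $m,L\in\N$ and $\ep>0$ there is a non-zero $x\in G_L$ such that $D_{v(x)+m}(x)<\ep$.
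\end{proposition}

\begin{proof}
Suppose this fails for some $m,L$ and $\ep$. Take $k$ and $c$ from Proposition \ref{prop:branching}, let $n$ be a large multiple of $k$, and write $Y:=a_{W_n}$ and $T:=T_n$. Define
\[
I_u:=I(W_n;[X]_{u+m}\mid[X]_u)=\sum_{j=u}^{u+m-1}I(W_n;[X]_{j+1}\mid[X]_j).
\]
By Lemma \ref{lem:info},
\begin{equation}\label{eq:little}
\sum_{u\ge u_n}I_u\le m\,I(W_n;X\mid[X]_{u_n})=o(n).
\end{equation}

We now bound $I_u$ from below. Put $Z:=(T,[Y]_u)$, which is a function of $W_n$. By \eqref{eq:split}, $[X]_u$ is a function of $Z$ and $X\circ\sigma^n$. So it is conditionally independent of $W_n$ given $Z$. The chain rule then gives
\begin{equation}\label{eq:condition}
I_u\ge I(W_n;[X]_{u+m}\mid[X]_u,Z)=I(W_n;[X]_{u+m}\mid Z)\ge I(Y;[X]_{u+m}\mid Z).
\end{equation}

Given $Z$ and $Y=y$, the point $X$ has law $\lambda_y:=(A\mu)*\delta_y$, where $A=A_{W_n}$ is determined by $T$. Let $\lambda$ be the law of $X$ given $Z$ alone, and let $Y'$ be a conditionally independent copy of $Y$ given $Z$. The last term of \eqref{eq:condition} is the mean relative entropy of $\lambda_Y$ with respect to $\lambda$, both viewed on $G/G_{u+m}$. By Pinsker's inequality and the triangle inequality,
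\begin{equation}\label{eq:pinsker}
I_u\ge\frac12\,\E\|\lambda_Y-\lambda\|_{u+m}^2\ge\frac18\,\E\|\lambda_Y-\lambda_{Y'}\|_{u+m}^2.
\end{equation}

Two independent samples from a probability vector agree with probability at most its largest entry. Hence
\[
\PP\big([Y]_{u+1}\ne[Y']_{u+1}\mid T\big)\ge\beta_u(\nu_T).
\]
On this event $v(Y-Y')=u$. The point $x:=A^{-1}(Y-Y')$ then satisfies $v(x)=u-v(W_n)$, and by \eqref{eq:scale},
\[
\|\lambda_Y-\lambda_{Y'}\|_{u+m}=D_{v(x)+m}(x).
\]
By our assumption this is at least $\ep$ whenever $u\ge v(W_n)+L$. We sum \eqref{eq:pinsker} over $u\ge u_n$ and use $\beta_u\le1$ for the remaining scales. By Proposition \ref{prop:branching} and \eqref{eq:lln}, this gives
\[
\sum_{u\ge u_n}I_u\ge\frac{\ep^2}{8}\left(\sum_{u\ge u_n}\E\,\beta_u(\nu_T)-\E\big(v(W_n)+L-u_n\big)^+\right)\ge\frac{\ep^2}{8}\big(cn-o(n)\big),
\]
which contradicts \eqref{eq:little}.
\end{proof}

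Self-similarity allows us to pass from one such translation to others.

\begin{lemma}\label{lem:pullback}
There are numbers $\ep_u$, tending to $0$ as $u\to\infty$, such that for all $i\in\Lambda$, $x\in G_u$ and $m\ge0$,
\[
D_{u+m-v_i}(A_i^{-1}x)\le q_i^{-1}D_{u+m}(x)+\ep_u.
\]
\end{lemma}

\begin{proof}
Fix $i$. Since $q_i\,\ph_i\mu\le\mu$, we can write $\ph_i\mu=g\mu$ with $0\le g\le q_i^{-1}$. Let $g_u$ be the $\mu$-average of $g$ on each coset of $G_u$, with the value $0$ on cosets of measure zero. Then $g_u\to g$ in $L^1(\mu)$. For $x\in G_u$ we have $(g_u\mu)*\delta_x=g_u\cdot(\mu*\delta_x)$, and $g_u$ is constant on cosets of $G_{u+m}$. Therefore
\[
\|(g\mu)*\delta_x-g\mu\|_{u+m}\le q_i^{-1}D_{u+m}(x)+2\|g-g_u\|_{L^1(\mu)}.
\]
The lemma follows from \eqref{eq:scale}.
\end{proof}

For an invariant subgroup $V$, put
\[
\Delta_V(u,m):=\max\{D_{u+m}(x):x\in V\cap G_u\}.
\]
We say that $\mu$ is \emph{saturated along} $V$ if $\lim_{u\to\infty}\Delta_V(u,m)=0$ for every $m\in\N$.

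\begin{proposition}\label{prop:saturated}
If $\iota<h$, then $\mu$ is saturated along an invariant subgroup $V\ne\{0\}$.
\end{proposition}

\begin{proof}
{\em Step 1.} We construct $V$. By Proposition \ref{prop:translation} there are non-zero points $x_j\to0$ with $D_{v(x_j)+j}(x_j)\to0$. Write $x_j=A_1^{n_j}y_j$ with $0\le v(y_j)<v_1$, so that $n_j\to\infty$. The set $G_0\setminus G_{v_1}$ is compact, so we may assume that $y_j\to y\ne0$. Define
\[
U:=\Big\{x\in G:\lim_{j\to\infty}D_{v_1n_j+m}(A_1^{n_j}x)=0\ \ \forall\,m\in\Z\Big\}.
\]
This is a subgroup of $G$. For fixed $m$ and large $j$ we have $y-y_j\in G_m$, so
\[
D_{v_1n_j+m}(A_1^{n_j}y)=D_{v_1n_j+m}(x_j)\le D_{v(x_j)+j}(x_j).
\]
Thus $y\in U$.

Let $x\in U\setminus\{0\}$, and apply Lemma \ref{lem:pullback} to $A_1^{n_j}x$ with $u=v_1n_j+v(x)$. Since $A_i$ commutes with $A_1$, we find that $A_i^{-1}x\in U$. So $A_i^{-1}U\subseteq U$ for all $i$. Put $B:=\prod_iA_i$, a similarity of order $\ell:=\sum_iv_i$. The subgroups $B^tU$ increase with $t$, and
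\[
A_i^{-1}B^tU\subseteq B^tU,\qquad A_iB^tU\subseteq B^{t+1}U.
\]
Hence the closure $V$ of $\bigcup_{t\ge0}B^tU$ is an invariant subgroup, and it contains $y$.

\medskip
{\em Step 2.} We show that
\begin{equation}\label{eq:inf}
\inf_u\Delta_V(u,m)=0\qquad\forall\,m\in\N.
\end{equation}
Since $G_0/G_m$ is finite, there are $t\ge0$ and a finite set $R\subseteq U$ such that $V\cap G_0\subseteq B^tR+G_m$. Put $k_j:=v_1n_j-\ell t$. Applying $A_1^{n_j}B^{-t}$ gives
\[
V\cap G_{k_j}\subseteq A_1^{n_j}R+G_{k_j+m}.
\]
So $\Delta_V(k_j,m)\le\max_{x\in R}D_{k_j+m}(A_1^{n_j}x)$, and this tends to $0$ by the definition of $U$.

\medskip
{\em Step 3.} We pass from one scale to all finer scales. Fix $u$ and $m$, let $u'>u+v_*$, and use \eqref{eq:stop} with $L=u'-u-v_*$. For $\bi\in\Lambda_L$ we have $u<u'-v(\bi)\le u+v_*$. If $x\in V\cap G_{u'}$, then $A_\bi^{-1}x\in V\cap G_u$, and \eqref{eq:scale} gives
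\[
D_{u'+m}(x)\le\sum_{\bi\in\Lambda_L}q_\bi\,D_{u'+m-v(\bi)}(A_\bi^{-1}x)\le\Delta_V(u,m+v_*).
\]
Therefore $\limsup_{u'\to\infty}\Delta_V(u',m)\le\inf_u\Delta_V(u,m+v_*)$, which is zero by \eqref{eq:inf}.
\end{proof}

\section{The dimension formula}\label{sec:formula}

It remains to compare $\mu$ with its image in a quotient.

\begin{lemma}\label{lem:quotient}
Let $V$ be an invariant subgroup, and let $\bar\mu$ be the image of $\mu$ in $G/V$. Then
\[
\dim\mu\le\dim V+\dim\bar\mu,
\]
with equality if $\mu$ is saturated along $V$.
\end{lemma}

\begin{proof}
The measure $\bar\mu$ is self-similar for the induced maps, so Lemma \ref{lem:exact} applies to it. Let $\bar X$ be the image of $X$. For $u\ge0$ and $m\ge1$,
\begin{equation}\label{eq:two}
H([X]_{u+m})-H([X]_u)=H\big([X]_{u+m}\mid[X]_u,[\bar X]_{u+m}\big)+H\big([\bar X]_{u+m}\mid[X]_u\big).
\end{equation}
Knowing the pair $([X]_u,[\bar X]_{u+m})$ is the same as knowing $X$ modulo
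\[
G_u\cap(V+G_{u+m})=(V\cap G_u)+G_{u+m}.
\]
Each coset $c$ of this subgroup consists of $N:=[V\cap G_u:V\cap G_{u+m}]\le Q^m$ cosets of $G_{u+m}$. By \eqref{eq:index}, applied to $V$, we have $|\log N-m\dim V|\le C$ with $C$ independent of $u$ and $m$. Taking $u=0$ in \eqref{eq:two}, we obtain
\[
H([X]_m)\le m\dim V+C+H([\bar X]_m).
\]
Dividing by $m$ and letting $m\to\infty$ proves the inequality.

Now suppose that $\mu$ is saturated along $V$, and fix $m>v_*$. Average $\mu*\delta_x$ over representatives $x$ of $(V\cap G_u)/(V\cap G_{u+m})$. The resulting measure gives mass $\mu(c)/N$ to each of the $N$ parts of $c$, and it is within $\Delta_V(u,m)$ of $\mu$ in $\|\cdot\|_{u+m}$. So the mean $\ell^1$ distance between the conditional distribution of $\mu$ on these parts and the uniform distribution tends to $0$ as $u\to\infty$. Since $N$ is bounded and entropy is continuous, the first term on the right of \eqref{eq:two} is $\log N-o(1)$.

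For the second term, let $u\ge1$ and condition on the prefix of $\om$ which belongs to $\Lambda_u$. This prefix determines $[X]_u$. Hence, by \eqref{eq:stop},
\[
H\big([\bar X]_{u+m}\mid[X]_u\big)\ge\sum_{\bi\in\Lambda_u}q_\bi\,H\big([\bar X]_{u+m-v(\bi)}\big)\ge H\big([\bar X]_{m-v_*}\big).
\]
Averaging \eqref{eq:two} over $u=m,2m,3m,\dots$ and using Lemma \ref{lem:exact}, we conclude that
\[
m\dim\mu\ge m\dim V-C+H\big([\bar X]_{m-v_*}\big).
\]
Dividing by $m$ and letting $m\to\infty$ gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Exact dimensionality is part of Lemma \ref{lem:exact}. Let $V$ be invariant. Lemmas \ref{lem:exact} and \ref{lem:info}, applied in $G/V$, give $\dim\bar\mu\le h(V)/\chi$. So $\dim\mu\le\dim V+h(V)/\chi$ by Lemma \ref{lem:quotient}.

We show that equality holds for some $V$, by induction on the index $[G_0:G_{v_1}]$. If $\iota=h$, then $V=\{0\}$ works by Lemma \ref{lem:exact}. This includes the case of index $1$, where $G$ is trivial.

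If $\iota<h$, then Proposition \ref{prop:saturated} and Lemma \ref{lem:quotient} give an invariant subgroup $V\ne\{0\}$ with $\dim\mu=\dim V+\dim\bar\mu$. As $V$ is non-trivial, $[V\cap G_0:V\cap G_{v_1}]>1$, so the index for $G/V$ is smaller than that for $G$. The invariant subgroups of $G/V$ are the groups $V'/V$ with $V'\supseteq V$ invariant. By the induction hypothesis, one of them satisfies
\[
\dim\bar\mu=\dim(V'/V)+\frac{h(V')}{\chi}.
\]
Thus $\dim\mu=\dim V'+h(V')/\chi$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\OO$ be the ring of integers of $K$, and let $\varpi$ be a uniformizer. We apply Theorem \ref{thm:general} with $G=K^d$, $G_u=\varpi^u\OO^d$, $b=|\varpi|^{-1}$ and $A_ix=r_ix$. The field $F$ is closed and not discrete, so $[K:F]$ is finite. Every $F$-subspace $V$ is therefore closed and invariant, and \eqref{eq:index} gives $\dim V=\dim_FV/[K:F]$. We must show that there are no other invariant subgroups.

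Let $V$ be invariant. Then $R:=\{a\in K:aV\subseteq V\}$ is a closed subring of $K$ which contains all the $r_i^{\pm1}$. Take $a\in R\setminus\{0\}$, of valuation $k$. The element $c:=a^{v_1}r_1^{-k}$ lies in $R\cap\OO^\times$. Since $\OO^\times$ is a compact group, $c^{-1}$ is a limit of positive powers of $c$, so $c^{-1}\in R$. Hence $a^{-1}=a^{v_1-1}r_1^{-k}c^{-1}\in R$. Thus $R$ is a closed subfield. It contains $F$, so $V$ is an $F$-subspace.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generate} and Theorem \ref{thm:Qp}]
If $d=1$ and $F=K$, then the only subspaces are $\{0\}$ and $K$, and Theorem \ref{thm:local} gives $\dim\mu=\min\{1,h/\chi\}$. If there is no exact overlap, take $q_i=|r_i|^s$. Then $h=H(\om_1)=s\chi$, so $\dim_HE\ge\dim\mu=\min\{1,s\}$. The opposite inequality follows by covering $E$ with the sets $\ph_\bi(E)$, $\bi\in\Lambda^n$. Finally, $\Q_p$ has no proper closed subfield, because $\Q$ is dense in it.
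\end{proof}

\begin{example}\label{ex:subfield}
Let $r_i\in K$ be any ratios for which $F\ne K$ and $s>1/[K:F]$. The field $F$ is uncountable, so we can choose $a_i\in F$ which are linearly independent over the countable field generated by the $r_i$. When $a_\bi$ is written as a linear combination of the $a_i$, the coefficient belonging to the first letter of $\bi$ has absolute value $1$, and all the others are smaller. So $\ph_\bi$ determines the first letter of $\bi$, and by induction all of $\bi$. There is thus no exact overlap. However, $E\subset F$, and so
\[
\dim_HE\le\frac1{[K:F]}<\min\{1,s\}.
\]
\end{example}

\begin{example}
Let $\lambda\in\Q_p$ be transcendental with $|\lambda|<1$, and let $\xi_0,\xi_1,\dots$ be independent copies of a random variable $\xi$ which takes finitely many rational values. There is no exact overlap, so the law of $\sum_j\xi_j\lambda^j$ has dimension $\min\{1,H(\xi)/\log|\lambda|^{-1}\}$. This is a $p$-adic counterpart of the main theorem of \cite{Varju}.
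\end{example}

\section{Sums of Cantor sets and convolutional codes}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
The set $C_D+\theta C_{D'}$ is self-similar for the maps
\[
x\mapsto\varpi x+a+\theta a',\qquad(a,a')\in D\times D'.
\]
Their similarity dimension is $\log(|D||D'|)/\log p=\dim_HC_D+\dim_HC_{D'}$. Two words which give the same map have the same length. Since $1$ and $\theta$ are linearly independent over $K_0$, and expansions in powers of $\varpi$ are unique, the two words are equal. In both cases $\varpi$ generates the dense subfield $K_0$, so Corollary \ref{cor:generate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codes}]
Put $K:=\F_2((z))$ and $\eta:=-\ep\log_2\ep-(1-\ep)\log_2(1-\ep)$. The hypothesis says that $n\eta\le d$. Write $e=\sum_{j\ge1}\om_jz^{j-1}$ with $\om_j\in\F_2^n$. The law $\mu$ of the syndrome $X:=\Theta e$ is self-similar for the maps
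\[
\ph_a(x)=zx+\Theta a,\qquad a\in\F_2^n,
\]
of $K^d$. Here $F=K$ and $\chi=\log2$. We claim that every subspace $V$ of $K^d$ satisfies
\begin{equation}\label{eq:code}
\dim_KV+\frac{h(V)}{\log2}\ge n\eta.
\end{equation}
For $V=K^d$ this is the hypothesis, so assume $V\ne K^d$. Let
\[
L:=\{y\in\F_2(z)^n:\Theta y\in V\},\qquad k:=\dim_{\F_2(z)}L.
\]

Let $P$ be an $n\times d$ matrix over $\F_2(z)$ of rank $d$. By the Cauchy--Binet formula, $\det(\Theta P)$ is a non-trivial linear combination of the $d\times d$ minors of $\Theta$, and so it is not zero. Thus $\Theta$ maps any $d$ or fewer independent vectors of $\F_2(z)^n$ to vectors which are independent over $K$. It follows that $k<d$ and $\dim_KV\ge k$.

Choose $k$ of the $n$ coordinates so that the projection onto them is injective on $L$. Let $e^{(N)}:=\sum_{j\le N}\om_jz^{j-1}$. The map induced by $\ph_{W_N}$ on $K^d/V$ determines $\Theta e^{(N)}$ modulo $V$, and hence $e^{(N)}$ modulo $L$. Together with the $k$ chosen coordinates of $e^{(N)}$, it therefore determines $e^{(N)}$. So its entropy is at least $N(n-k)\eta\log2$. The left side of \eqref{eq:code} is thus at least $k+(n-k)\eta\ge n\eta$, which proves the claim.

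By Theorem \ref{thm:local} and Lemma \ref{lem:exact} we now have
\[
I(\om_1;X)=\chi\dim\mu\ge n\eta\log2=H(\om_1).
\]
Lemma \ref{lem:info} then gives $H(W_N\mid X)=0$ for all $N$. So there is a Borel map $\Psi$ with $e=\Psi(\Theta e)$ almost surely. Since $\Theta(c+e)=\Theta e$ for $c\in\ker\Theta$, the map $y\mapsto y-\Psi(\Theta y)$ has the required property.
\end{proof}

\section{Open Problems}\label{sec:open}

We used commutativity of the linear parts in Propositions \ref{prop:branching} and \ref{prop:saturated}. This is no restriction on a field, but it excludes some similarities of $K^d$.

\begin{question}
Does Theorem \ref{thm:general} remain true for similarities which do not commute?
\end{question}

Our method concerns Shannon entropy, and it gives no uniform bound on the measure of balls.

\begin{question}
Let $\mu$ be a self-similar measure on $\Q_p$ without exact overlaps. Are its $L^q$ dimensions given by the formula of \cite{Shmerkin}?
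\end{question}

Cheng et al.~\cite{CFMZ} proved that real Bernoulli convolutions with rational parameter in $(1/2,1)$ are absolutely continuous.

\begin{question}
Suppose the maps \eqref{eq:ifs} on $\Q_p$ have rational coefficients and $h>\chi$. Is $\mu$ absolutely continuous? Does $E$ contain a ball?
\end{question}

Finally, Theorem \ref{thm:codes} is qualitative.

\begin{question}
For an explicit matrix such as $\Theta=(1,\sum_{k\ge0}z^{2^k})$, and a rate below capacity, how fast does the probability of decoding the first digit wrongly from the first $N$ received digits tend to zero?
\end{question}

\end{document}
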